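\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\title[Fujita's Very Ampleness Conjecture in Codimension 2]{On Fujita's Very Ampleness Conjecture in Codimension 2}
\author{Claude}
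\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an ample line bundle $A$ on a smooth complex projective $n$-fold $X$ and any $m\geq 14n(\log n+6)$, we prove that $|K_X+mA|$ is an embedding outside a closed subset of codimension at least $3$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a smooth complex projective variety of dimension $n$, and $\log$ is the natural logarithm. An ample line bundle $A$ may have no sections at all, and no multiple of it depending only on $n$ need be very ample. Fujita \cite{Fuj87} predicted that adding the canonical bundle removes this lack of uniformity.

\begin{conj}[Fujita]
If $A$ is ample on $X$, then $K_X+mA$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$.
\end{conj}

Global generation was proved in dimensions $2$ to $5$ by Reider \cite{Rei88}, Ein and Lazarsfeld \cite{EL93}, Kawamata \cite{Kaw97}, and Ye and Zhu \cite{YZ20}. General bounds were found in \cite{AS95}, \cite{Hel97} and \cite{GL24}, and a linear one by Han \cite{Han26}. The recent preprint \cite{OAI26} obtains the sharp bound in every dimension. Angehrn and Siu \cite{AS95} also separate distinct points, and so does Han.

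Much less is known about tangent vectors. The second half of the conjecture holds for surfaces \cite{Rei88} and for some special classes of varieties (see \cite{Dao26} and the references there). For threefolds there is a conditional approach in \cite{BBMT14}. The uniform very ampleness theorems of Demailly \cite{Dem93} and Siu \cite{Siu96} concern $2K_X+mA$, and the theorem of Ein, K\"uchle and Lazarsfeld \cite{EKL95} on jets of $K_X+mA$ concerns general points. In arbitrary dimension, we have found no published bound on $m$ in terms of $n$ that even prevents the adjoint map from ramifying along a divisor.

Let us describe the difficulty. To separate tangent vectors at $x$, one looks for a $\Q$-divisor $\Delta$ of small degree with $\mult_x\Delta\geq n+1$. Such divisors exist, but their non-klt loci may have positive dimension at $x$. For global generation one shrinks this locus by the induction of Ein and Helmke, which keeps the pair log canonical at $x$. A divisor of multiplicity $n+1$ is never log canonical, so the multiplicity bounds that drive this induction are lost.

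We use the induction only at auxiliary points. Suppose that $y$ is a very general point of $X$, or of any prime divisor on $X$. The induction and Han's multiplicity bound make $y$ a log canonical center in degree $O(n)$. After reduction modulo $p$, letting $y$ vary turns this into a much stronger statement: the sections of degree $O(nq)$ span $\O_y/\m_y^{[q]}$, the space of monomials with all exponents less than $q=p^e$. We call such points \emph{good}. This is a lower bound for the Frobenius--Seshadri constant of Musta\c{t}\u{a} and Schwede \cite{MS14}, and the idea of varying the point comes from \cite{EKL95}.

The main step transfers this information from a good point $y$ to an \emph{arbitrary} point $x$. We multiply about $\log n$ sections, chosen at random according to their exponents at $y$. The exponents are coupled so that their sum is constant, which makes the product klt along a prescribed divisorial valuation whose center contains $y$. Each exponent has nearly maximal entropy, which forces a high order of vanishing at $x$. Exponential sums of vanishing orders are the central tool of \cite{OAI26}, and couplings of this kind appear in constructions of sum-free sets \cite{KSS18}, \cite{LS19}.

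Now let $x$ be a very general point of a subvariety $T$ of codimension $2$. Every subvariety through $x$ that is not contained in $T$ has good points. So we obtain a divisor $\Delta$ whose non-klt locus lies in $T$ near $x$. Since $x$ is a good point \emph{of $T$}, the Frobenius trace, used as in \cite{Sch14} and \cite{MS14}, then produces the required sections.

\begin{mainthm}
Put $\sigma=14n(\log n+6)$. Suppose that $L$ is an ample line bundle on $X$ with $L^d\cdot Z\geq\sigma^d$ for all $d\geq1$ and all $d$-dimensional subvarieties $Z\subseteq X$. Then $|K_X+L|$ defines an injective morphism, and this morphism is an embedding outside a closed subset of codimension at least $3$. In particular, this holds for $L=mA$ whenever $A$ is ample and $m\geq\sigma$.
\end{mainthm}

The new assertion is the one about tangent vectors. Projective space shows that $\sigma$ must grow at least linearly, so the bound has the right order up to the logarithm. The theorem falls short of Fujita's conjecture in two respects: this logarithm, and the points of codimension at least $3$. At those points we obtain no uniform bound, even for threefolds.

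Section \ref{sec:centers} bounds the degree needed to make a point a log canonical center. Section \ref{sec:good} introduces good points and shows that they exist in codimension $1$. Section \ref{sec:order} contains the entropy argument, and Section \ref{sec:trace} constructs sections by means of the trace. These pieces are assembled in Section \ref{sec:proof}. The probabilistic lemma that we need is in Appendix \ref{sec:app}.

\section{The degree of a zero-dimensional center}\label{sec:centers}

For $n\leq2$ the Main Theorem follows from Riemann--Roch and Reider's theorem. From now on $n\geq3$, the pair $(X,L)$ is as in the Main Theorem, and
\[
\lambda=\frac{14n}{3\sigma}=\frac{1}{3(\log n+6)},\qquad s=\lceil\log(11n)\rceil+1 .
\]
Since $s<\log n+5$ and $\sqrt{8e}<14/3$, we have
\begin{equation}\label{eq:budget}
(3s+2)\lambda<1\qquad\text{and}\qquad \frac{\sqrt{8e}\,n}{\sigma}<\lambda .
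\end{equation}
Fix a number $\lambda'$ with $\sqrt{8e}\,n/\sigma<\lambda'<\lambda$.

Let $Y\subseteq X$ be a subvariety of positive dimension. A \emph{$\Q$-divisor of degree $t$} on $Y$ is a divisor $\frac1N\dv f$ with $0\neq f\in H^0(Y,NtL)$. We write $A(E)$ for the log discrepancy of a prime divisor $E$ over a smooth variety, and $\J$ for multiplier ideals. We freely trivialize line bundles near a point.

Let $y$ be a smooth point of $Y$, and let $B$ be an effective $\Q$-divisor near $y$ with $(Y,B)$ log canonical at $y$. Its \emph{deficit} $\df_y(B)$ is the log canonical threshold of $\m_y$ with respect to $(Y,B)$. If the pair is klt at $y$, we regard $Y$ as its minimal log canonical center. We need two known results.

\begin{lemma}[Ein, Helmke]\label{lem:deficit}
Let $Z$ be the minimal log canonical center of $(Y,B)$ at $y$. Let $D$ be an effective $\Q$-divisor not containing $Z$ such that $(Y,B+D)$ is log canonical at $y$, with minimal center strictly smaller than $Z$. Then
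\[\df_y(B+D)\leq\df_y(B)-\ord_y(D|_Z).\]
\end{lemma}

See \cite[Lemma 4.6]{Ein97}, \cite{Hel99} or \cite[\S2]{YZ20}. The order is measured by powers of the maximal ideal of $\O_{Z,y}$.

\begin{thm}[{Han \cite[Theorem 1.4]{Han26}}]\label{thm:Han}
Suppose that the minimal log canonical center $Z$ of $(Y,B)$ at $y$ has dimension $d>0$ and embedding dimension $d+c$ at $y$. Put $b=\df_y(B)$ and $a=(d-b)/2$. Then $0<b\leq d$ and
\[\mult_yZ\leq\frac{(a+c)^{a+c}}{a^ac^c},\]
where the quotient is $1$ if $ac=0$.
\end{thm}

Both statements are immediate when $Z=Y$. The next proposition is Han's argument, with a boundary added and a cruder constant. It is important that the degree of the boundary plays no role.

\begin{prop}\label{prop:center}
There is a $\Q$-divisor $G$ on $Y$ of degree at most $\lambda'$ such that $(Y,B+G)$ is log canonical at $y$ and has $\{y\}$ as a log canonical center.
\end{prop}

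\begin{proof}
Choose $\rho>1$ with $\rho\sqrt{8e}\,n/\sigma\leq\lambda'$, and put $G_0=0$. Given $G_i$, let $Z_i$ be the minimal center of $(Y,B+G_i)$ at $y$ and let $b_i$ be the deficit. Suppose that $d=\dim Z_i>0$. In Theorem \ref{thm:Han} we have $a+c\leq n$ and $a\leq d/2$. Moreover $(1+a/c)^c\leq e^a$, and $(en/a)^a$ increases with $a$ on $(0,n]$. Hence $\mult_yZ_i\leq(2en/d)^{d/2}$, and therefore
\[(\mult_yZ_i)^{1/d}\leq\sqrt{2en/b_i}.\]
Compare the Hilbert polynomial of $L|_{Z_i}$ with the Hilbert--Samuel polynomial of $Z_i$ at $y$, and lift sections to $Y$ by Serre vanishing. This gives a $\Q$-divisor $D$ of degree $1$, not containing $Z_i$, with
\[\ord_y(D|_{Z_i})\geq\frac{\sigma}{\rho}\sqrt{\frac{b_i}{2en}} .\]
Let $t_i$ be the log canonical threshold of $D$ at $y$ with respect to $(Y,B+G_i)$, and put $G_{i+1}=G_i+t_iD$. Then $Z_{i+1}\subseteq Z_i\cap\operatorname{Supp}D$, so $Z_{i+1}\subsetneq Z_i$. By Lemma \ref{lem:deficit},
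\[t_i\leq\frac\rho\sigma(b_i-b_{i+1})\sqrt{2en/b_i}\leq\frac\rho\sigma\int_{b_{i+1}}^{b_i}\sqrt{2en/u}\;du .\]
The process ends with the center $\{y\}$. Since $b_0\leq n$, we get $\sum t_i\leq\rho\sqrt{8e}\,n/\sigma$.
\end{proof}

\section{Good points in codimension one}\label{sec:good}

Any finite collection of complex varieties, morphisms, sheaves and sections has a \emph{model} over a finitely generated subring $R\subset\C$. A \emph{reduction} is the base change along a homomorphism from $R$ to a field of characteristic $p>0$. It is \emph{closed} if the kernel is a maximal ideal. We always invert enough elements of $R$ that the given objects are flat, and that smoothness, geometric integrality, ampleness, and the centers and log discrepancies of the given divisors are preserved. The letters $q$ and $Q$ denote powers of $p$, and $I^{[q]}$ is the ideal generated by the $q$-th powers of the elements of $I$.

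On a smooth variety over an algebraically closed field of characteristic $p$, let $\Tr_q\colon F^e_*\omega\to\omega$ be the trace of the $q$-th power Frobenius, where $q=p^e$. Locally we regard it as a map $F^e_*\O\to\O$. We use the following comparison of multiplier ideals and test ideals. It is \cite[Theorem 6.8]{HY03}, combined with the description of test ideals in \cite[\S2]{BMS08}.

\begin{thm}\label{thm:HY}
Let $\mathfrak a$ be a nonzero ideal on a smooth complex variety and let $N\geq1$. After inverting an element of $R$, in every closed reduction over an algebraically closed field the ideal $\J(\mathfrak a^{1/N})$ reduces to $\Tr_q(\mathfrak a^{\lceil q/N\rceil})$ for all $q\gg0$. In particular, if $\sum c_i\dv f_i$ is klt at $y$, then $\prod f_i^{\lceil c_iq\rceil}\notin\m_y^{[q]}$ for $q\gg0$ in these reductions.
\end{thm}

The next two lemmas are standard.

\begin{lemma}\label{lem:val}
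Let $U'\to U$ be a birational morphism of smooth varieties over an algebraically closed field of characteristic $p$. Let $E\subset U'$ be a prime divisor with center $Z$, and let $y\in Z$. If $g\in\O_{U,y}$ and $\ord_Eg\geq qA(E)$, then $g\in I_Z^{[q]}$.
\end{lemma}

\begin{proof}
Let $\omega$ generate $\omega_U$ at $y$, and let $h\in\O_{U,y}$. The form $hg\omega$ vanishes to order at least $qA(E)$ along $E$, so its trace vanishes to order at least $A(E)$. As $\omega$ has order $A(E)-1$, we get $\Tr_q(hg)\in I_Z$. The module $F^e_*\O_{U,y}$ is free, and every linear functional on it has the form $\Tr_q(h\,\cdot)$. Hence $g\in I_Z^{[q]}$.
\end{proof}

\begin{Def}
Let $y$ be a smooth point of a subvariety $Y\subseteq X$. A reduction of $(Y,L,y)$ is \emph{cubical} if
\[H^0(Y,lL)\longrightarrow\O_{Y,y}/\m_y^{[q]}\]
is surjective for some $q>1$ and some $l\leq\lambda(q-1)$. We call $y$ a \emph{good point of $Y$} if every model of $(Y,L,y)$ has a cubical closed reduction.
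\end{Def}

Being cubical is unaffected by field extension. A maximal ideal of a finitely generated ring contracts to a maximal ideal in each finitely generated subring. Thus we may enlarge $R$ when proving that a point is good, as well as when using it.

\begin{lemma}[cf. \cite{MS14}]\label{lem:box}
Consider a cubical reduction, regular parameters $z_1,\dots,z_d$ at $y$, and an integer $r\geq1$. For arbitrarily large $Q$ there is $l\leq r\lambda Q+O(1)$ such that
\[H^0(Y,lL)\longrightarrow\O_{Y,y}/(z_1^Q,\dots,z_{d-1}^Q,z_d^{rQ})\]
is surjective.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. If $V$ spans $\O_y/\m_y^{[q]}$, then it generates $\O_y$ over $\O_y^q$. If also $V'$ spans $\O_y/\m_y^{[Q]}$, the products $vv'^q$ span $\O_y/\m_y^{[qQ]}$. By induction, for each power $Q$ of $q$ some $V=H^0(Y,l_0L)$ with $l_0\leq\lambda(Q-1)$ spans $\O_y/\m_y^{[Q]}$.

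Fix $N$ with $NL$ very ample. The ideal in the statement does not depend on the choice of the last parameter, so we may take $z_d\in H^0(Y,NL)$. Multiply an element of $V$ congruent to $z_d^{Q-1}$ by $z_d$. The result $u\in H^0(Y,(l_0+N)L)$ is a unit times $z_d^Q$ modulo $(z_1^Q,\dots,z_{d-1}^Q)$. Let $u_0$ be a section of the same bundle with $u_0(y)\neq0$. Then the spaces $u^ju_0^{r-1-j}V$, for $0\leq j<r$, together span the quotient.
\end{proof}

\begin{prop}\label{prop:good}
Suppose that $Y$ and $L$ are defined over a countable algebraically closed field $F\subset\C$. Let $y$ be a smooth point of $Y$, and let $W$ be the smallest subvariety defined over $F$ that contains $y$. If $W$ has positive dimension and codimension at most $1$ in $Y$, then $y$ is a good point of $Y$.
\end{prop}

\begin{proof}
We treat the case where $W$ is a divisor. If $W=Y$, the same proof applies with the coordinate $z$ and the boundaries omitted.

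\emph{Step 1: choices in characteristic zero.}
Choose over $F$ an affine neighborhood $U$ of $y$ on which $L$ is trivial, with \'etale coordinates $z,t_1,\dots,t_d$ such that $W\cap U=\{z=0\}$. We may assume that the coordinates are ratios of sections of some $N_0L$, with a common denominator that is invertible on $U$. The numbers $\xi_\nu=t_\nu(y)$ are algebraically independent over $F$.

Choose $\delta=1/M$, with $M$ an integer, such that $\lambda'+2N_0\delta<\lambda$. For $0\leq i\leq M$, apply Proposition \ref{prop:center} to the boundary $i\delta W$. We obtain $G_i=\frac1N\dv f_i$ of degree at most $\lambda'$ and a prime divisor $E_i$ with center $y$ such that $i\delta W+G_i$ is log canonical at $y$ and
\[\ord_{E_i}(i\delta W+G_i)=A(E_i).\]
Fix a rational $\varepsilon\in(0,1)$ with $\varepsilon A(E_i)\leq\delta$ for all $i$. For $i<M$ the pair $(Y,i\delta W+(1-\varepsilon)G_i)$ is klt at $y$. By adjunction, so is $(W,(1-\varepsilon)G_M|_W)$.

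\emph{Step 2: reduction.}
Let $R_0\subset F$ be a finitely generated ring of definition for the objects chosen over $F$. Let $R\supset R_0$ be an arbitrarily large ring of definition for all the data. After inverting an element of $R$, the map $\xi\colon\Spec R\to\mathbb A^d_{R_0}$ is smooth, and Theorem \ref{thm:HY} applies to the klt pairs above. Choose $R_0\to k=\overline{\mathbb F}_p$ such that $\Spec(R\otimes_{R_0}k)$ is nonempty. Let $S$ be one of its components and put $\Omega=k(S)$. The differentials $d\xi_\nu$ are independent, so the monomials $\xi^\beta$ with $0\leq\beta_\nu<q$ are linearly independent over $\Omega^q$.

We now work in the reduction over $\overline\Omega$. Put
\[a_i=\lceil i\delta(q-1)\rceil,\qquad c=\lceil(1-\varepsilon)q/N\rceil .\]
For $q\gg0$ and every $i$ we have
\begin{equation}\label{eq:notin}
z^{a_i}f_i^{\,c}\notin\m_y^{[q]}.
\end{equation}
Indeed, this is an open condition on $S$, and it holds at a fixed closed point by Theorem \ref{thm:HY}. For $i=M$ we apply that theorem on $W$ and use $a_M=q-1$.

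Let $h$ be a monomial in $z$ and the $t_\nu-\xi_\nu$ such that $hz^{a_i}f_i^{\,c}\notin\m_y^{[q]}$. Lemma \ref{lem:val} gives $\deg h+(q-1)(1-\varepsilon)A(E_i)<qA(E_i)$. Therefore
\begin{equation}\label{eq:degh}
\deg h\leq\delta q+A(E_i).
\end{equation}

\emph{Step 3: sections generating socles.}
Fix $0\leq j<q$ and consider
\[\mathfrak c_j=(\m_y^{[q]}:z^{q-1-j})=(z^{j+1},\,t_1^q-\xi_1^q,\dots,t_d^q-\xi_d^q).\]
Take the least $i$ with $a_i\geq q-1-j$, and let $a=a_i-(q-1-j)$. Then $a\leq\delta q+1$, and $z^af_i^{\,c}\notin\mathfrak c_j$ by \eqref{eq:notin}. Choose a monomial $h$ of largest degree with $hz^af_i^{\,c}\notin\mathfrak c_j$. This element generates the socle of $\O_y/\mathfrak c_j$. By \eqref{eq:degh}, it is a unit times a global section of a multiple of $L$ of degree at most $(\lambda'+2N_0\delta)q+O(1)$, uniformly in $j$.

Fix a large $q$, and put $l=\lfloor\lambda(q-1)\rfloor$ and $V=H^0(Y_k,lL)$. After multiplying by a section that does not vanish at $y$, we conclude that the image of $V\otimes_k\overline\Omega$ in $\O_y/\mathfrak c_j$ contains
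\begin{equation}\label{eq:socle}
z^j\prod_{\nu=1}^d(t_\nu-\xi_\nu)^{q-1}=\sum_{0\leq\beta_\nu<q}\Bigl(\prod_{\nu=1}^d\xi_\nu^{\,q-1-\beta_\nu}\Bigr)z^jt^\beta .
\end{equation}

\emph{Step 4: the full cube.}
The monomials $z^\gamma t^\beta$ with all exponents less than $q$ form a basis of $\O(U_k)$ over $\O(U_k)^q$. If $f=\sum f_{\gamma\beta}^q\,z^\gamma t^\beta$, then $f\equiv\sum f_{\gamma\beta}(y)^q\,z^\gamma t^\beta$ modulo $\m_y^{[q]}$. So, in the basis $z^\gamma t^\beta$ with $\gamma\leq j$, the image of $V\otimes\overline\Omega$ in $\O_y/\mathfrak c_j$ is defined by linear equations over $\Omega^q$. The coefficients in \eqref{eq:socle} are linearly independent over $\Omega^q$. Hence this image contains each $z^jt^\beta$ separately.

This holds for all $j<q$, so $V\otimes\overline\Omega$ maps onto $\O_y/\m_y^{[q]}$. Surjectivity is open on $S$, and a general closed point of $S$ gives a cubical closed reduction.
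\end{proof}

\section{Raising the multiplicity at an arbitrary point}\label{sec:order}

Using \eqref{eq:budget}, fix a rational number $a$ with
\[3s\lambda<a<1-2\lambda .\]
In the following proposition, the point $x$ need not be related to $E$ in any way.

\begin{prop}\label{prop:entropy}
Let $E$ be a prime divisor over $X$ whose center $Z$ has positive dimension. Suppose that some smooth point $y$ of $Z$ is a good point of $X$. Then for every $x\in X$ there is a $\Q$-divisor $D$ of degree $a$ such that
\[\mult_xD\geq n+1+\tfrac1{250}\qquad\text{and}\qquad\ord_ED<A(E).\]
\end{prop}

\begin{proof}
Choose regular parameters $z_1,\dots,z_n$ at $y$ with $I_Z\subseteq(z_1,\dots,z_{n-1})$. Take a model over $R$ of all the data, including a smooth birational model of $X$ containing $E$. Let $\mathfrak p\subset R$ be a maximal ideal giving a cubical reduction. Choose a discrete valuation ring $\Lambda\subset\operatorname{Frac}R$ dominating $R_{\mathfrak p}$, with residue field $\kappa$. By Lemma \ref{lem:box}, for arbitrarily large $Q$ and some $l\leq3\lambda Q+O(1)$, the map
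\[H^0(X_\Lambda,lL)\longrightarrow\mathcal B:=\kappa[z_1,\dots,z_n]/(z_1^Q,\dots,z_{n-1}^Q,z_n^{3Q})\]
is surjective. Here we use that $l\to\infty$, so that sections lift from $\kappa$ to $\Lambda$ by Serre vanishing. Let $\Pi\subset\mathbb N^n$ be the box of exponents of the nonzero monomials of $\mathcal B$.

\emph{Step 1: an exponential sum.}
Let $\mathcal F^j\subseteq H^0(X_\Lambda,lL)$ consist of the sections that vanish to order at least $j$ at $x$ \emph{in characteristic zero}. Let $\mathcal B^j$ be its image in $\mathcal B$. The module $\mathcal F^j/\mathcal F^{j+1}$ is free of rank at most $\binom{n+j-1}{n-1}$, so the same number bounds $\dim\mathcal B^j/\mathcal B^{j+1}$. Also $\mathcal B^0=\mathcal B$, and $\mathcal B^j=0$ for large $j$.

The \emph{initial exponent} of a nonzero element of $\mathcal B$ is the least of its exponents in the graded lexicographic order. A subspace has as many initial exponents as its dimension. For $\alpha\in\Pi$, let $g(\alpha)$ be the largest $j$ such that $\alpha$ is an initial exponent of $\mathcal B^j$. Choose $f_\alpha\in\mathcal F^{g(\alpha)}$ whose image has initial exponent $\alpha$. The function $g$ takes the value $j$ exactly $\dim\mathcal B^j/\mathcal B^{j+1}$ times. With $\theta=Q/s$, it follows that
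\begin{equation}\label{eq:sum}
\sum_{\alpha\in\Pi}e^{-g(\alpha)/\theta}\leq\sum_{j\geq0}\binom{n+j-1}{n-1}e^{-j/\theta}=(1-e^{-1/\theta})^{-n}\leq(\theta+1)^n .
\end{equation}

\emph{Step 2: random exponents.}
Take $n$ independent copies $(U_i^{(1)},\dots,U_i^{(s)})$, $1\leq i\leq n$, of the random vector of Lemma \ref{lem:mix}. For $1\leq\nu\leq s$ put
\[\alpha^{(\nu)}=\bigl(\lfloor\theta U_1^{(\nu)}\rfloor,\dots,\lfloor\theta U_{n-1}^{(\nu)}\rfloor,\lfloor3\theta U_n^{(\nu)}\rfloor\bigr).\]
We have $\sum_\nu U_i^{(\nu)}=s$, and almost surely none of the numbers being rounded is an integer. Hence almost surely
\begin{equation}\label{eq:inbox}
\alpha^{(1)}+\dots+\alpha^{(s)}\in\Pi ,
\end{equation}
and in particular each $\alpha^{(\nu)}$ lies in $\Pi$. The coordinates of each $\alpha^{(\nu)}$ are independent. By Lemma \ref{lem:mix}, its Shannon entropy satisfies
\[H(\alpha^{(\nu)})\geq n\log\theta+n+\log3-\frac{n}{11n-1}.\]
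On the other hand, Jensen's inequality and \eqref{eq:sum} give
\[H(\alpha^{(\nu)})-\frac{\mathbb E\,g(\alpha^{(\nu)})}{\theta}\leq\log\sum_{\alpha\in\Pi}e^{-g(\alpha)/\theta}\leq n\log(\theta+1).\]
For $n\geq3$ we have $\log3-\frac n{11n-1}\geq\log3-\frac3{32}>1+\frac1{250}$. So for large $Q$,
\[\mathbb E\sum_{\nu=1}^sg(\alpha^{(\nu)})\geq\bigl(n+1+\tfrac1{250}\bigr)Q .\]
Choose an outcome for which \eqref{eq:inbox} holds and the sum is at least its expectation.

\emph{Step 3: the divisor.}
Let $f=\prod_\nu f_{\alpha^{(\nu)}}\in H^0(X_\Lambda,slL)$. In characteristic zero, $\ord_xf\geq(n+1+\frac1{250})Q$. By \eqref{eq:inbox}, the image of $f$ in $\mathcal B$ is nonzero, with initial exponent $\sum\alpha^{(\nu)}$. Since $I_Z^{[Q]}\subseteq(z_1^Q,\dots,z_{n-1}^Q)$, the reduction of $f$ is not in $I_Z^{[Q]}$. By Lemma \ref{lem:val}, applied over $\overline\kappa$, its order along the reduction of $E$ is less than $QA(E)$. The order along a divisor can only increase under reduction, so $\ord_Ef<QA(E)$.

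The divisor $\frac1Q\dv f$ has degree $sl/Q$, which is less than $a$ for large $Q$. We obtain $D$ by adding a $\Q$-divisor that does not contain $Z$.
\end{proof}

\begin{cor}\label{cor:delta}
Let $T\subset X$ be a subvariety and $x\in T$. Suppose that every subvariety $Z$ with $x\in Z\not\subseteq T$ has a smooth point that is a good point of $X$. Then there is a $\Q$-divisor $\Delta$ of degree $a$ such that $\J(\Delta)\subseteq\m_x^2$ and the zero locus of $\J(\Delta)$ is contained in $T$ near $x$.
\end{cor}

\begin{proof}
For $i$ with $ia\in\mathbb Z$, let $\mathfrak b_i$ be the base ideal of $V_i=H^0(X,iaL\otimes\m_x^{i(n+1)})$. Since $a\sigma>n+1$, it is nonzero for large $i$. Put $\rho=(n+1)/(n+1+\frac1{250})$, and choose $j$ with $ja\in\mathbb Z$ and $1-1/j>\rho$. Let $J$ be the asymptotic multiplier ideal of $\mathfrak b_\bullet$ with exponent $j$, and fix $i\geq2$ with $J=\J(\mathfrak b_i^{j/i})$. By subadditivity \cite[\S11.2]{Laz04}, $\mathfrak b_{ju}\subseteq J^u$ for every $u\geq1$.

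Take $\Delta=\frac1i\dv f$ for a general $f\in V_i$. Then $\J(\Delta)=\J(\mathfrak b_i^{1/i})$ by \cite[Proposition 9.2.26]{Laz04}. Also $\J(\Delta)\subseteq\m_x^2$, because $\mult_x\Delta\geq n+1$.

Suppose that the zero locus of $\J(\Delta)$ has a component $Z$ with $x\in Z\not\subseteq T$. Then $Z$ has positive dimension and is the center of a divisor $E$ with $\ord_E\mathfrak b_i\geq iA(E)$. Hence $\ord_EJ\geq(j-1)A(E)$. The inclusions $\mathfrak b_{ju}\subseteq J^u$ now show that every $\Q$-divisor of degree $a$ and multiplicity at least $n+1$ at $x$ has order at least $(1-1/j)A(E)$ along $E$. Take $D$ from Proposition \ref{prop:entropy}, and add to $\rho D$ a $\Q$-divisor of degree $(1-\rho)a$ that does not contain $Z$. The result has order less than $\rho A(E)$ along $E$, a contradiction.
\end{proof}

\section{Separating tangent vectors}\label{sec:trace}

Nadel vanishing would suffice if $x$ were an isolated zero of $\J(\Delta)$. The next proposition allows the zero locus to be arbitrarily singular and nonreduced, as long as its support lies in a subvariety of which $x$ is a good point.

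\begin{prop}\label{prop:trace}
Let $x$ be a good point of a subvariety $T\subsetneq X$ of positive dimension. Let $\Delta$ be a $\Q$-divisor of degree $a$ such that $\J(\Delta)\subseteq\m_x^2$ and the zero locus of $\J(\Delta)$ is contained in $T$ near $x$. Then $H^0(X,K_X+L)\to\O_{X,x}/\m_x^2$ is surjective.
\end{prop}

\begin{proof}
Otherwise some nonzero linear functional $\phi$ on $\O_{X,x}/\m_x^2$ kills all global sections. It vanishes on an ideal $\mathfrak c$ of colength $2$ with $\m_x^2\subseteq\mathfrak c\subseteq\m_x$. Let $c\in(0,1]$ be the least number with $\phi(\J(c\Delta))=0$.

Let $I$ be the ideal of $T$, and choose $N_0$ such that $I\otimes N_0L$ is globally generated. Fix a rational $\delta>0$ with
\begin{equation}\label{eq:room}
a+2\lambda+N_0\delta<1 .
\end{equation}
For a rational $c'<c$ close to $c$, the mixed multiplier ideal satisfies $\J(c'\Delta;I^\delta)\subseteq\J(c\Delta)$ at $x$. To see this, consider the prime divisors on a log resolution of $\Delta$ and $I$ whose centers contain $x$. Those with center not contained in $T$ impose no condition on $\J(c\Delta)$. For the finitely many others we have $\ord_EI\geq1$, and so $c'\ord_E\Delta+\delta\ord_EI\geq c\ord_E\Delta$.

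Write $c'\Delta=\frac1N\dv f$, with $f\in H^0(X,Nc'aL)$ and $N\delta\in\mathbb Z$. Then
\[\phi\bigl(\J(f^{1/N})\bigr)\neq0,\qquad\phi\bigl(\J((fI^{N\delta})^{1/N})\bigr)=0 .\]
Choose a model in which these relations, the relation $\phi(\mathfrak c)=0$, and the global generation of $I\otimes N_0L$ hold in every reduction. We also require that $H^0(X,K_X+L)$ commute with base change and that Theorem \ref{thm:HY} apply to both ideals. Pass to a closed reduction, over an algebraically closed field, in which $(T,L,x)$ is cubical. There $\phi$ still kills $H^0(X,K_X+L)$.

For large $Q$ and $u=\lceil Q/N\rceil$ we have
\[\phi\Tr_Q(f^u\O_{X,x})\neq0,\qquad\phi\Tr_Q(f^uI^{N\delta u})=0 .\]
Let $j<N\delta u$ be the largest integer with $\phi\Tr_Q(f^uI^j)\neq0$. There is a product $g$ of $j$ global sections of $I\otimes N_0L$ such that the additive map
\[\psi(h)=\phi\Tr_Q(f^ugh),\qquad h\in\O_{X,x},\]
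is nonzero. It vanishes on $I$ by the choice of $j$, and on $\mathfrak c^{[Q]}$ because $\Tr_Q(\mathfrak c^{[Q]})\subseteq\mathfrak c$.

The image of $\mathfrak c$ in $\O_{T,x}$ contains $(z_1,\dots,z_{d-1},z_d^2)$ for suitable regular parameters. By Lemma \ref{lem:box}, for arbitrarily large $Q$ and some $l\leq2\lambda Q+O(1)$, the space $H^0(T,lL)$ maps onto $\O_{X,x}/(I+\mathfrak c^{[Q]})$. Put
\[l'=Q-uNc'a-jN_0 .\]
By \eqref{eq:room}, $l'-l\to\infty$. For large $Q$, therefore, $K_X+(l'-l)L$ is globally generated, and all sections of $(K_X+l'L)|_T$ extend to $X$. So $H^0(X,K_X+l'L)$ maps onto $\O_{X,x}/(I+\mathfrak c^{[Q]})$, and it contains a section $h$ with $\psi(h)\neq0$.

Now $f^ugh$ is a global section of $K_X+QL$. Its trace is a global section of $K_X+L$ on which $\phi$ does not vanish. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

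\subsection{Points}
This part is essentially known \cite{AS95}, \cite{Han26}. We include the short argument under our numerical hypothesis.

Suppose that $G$ is a $\Q$-divisor of degree less than $1$ that is log canonical at $x$ and has $\{x\}$ as a log canonical center. For $0<\varepsilon\ll\delta\ll1$, the point $x$ is an isolated zero of $\J((1-\varepsilon)G;\m_x^\delta)$. By Nadel vanishing, $K_X+L$ has a section that does not vanish at $x$. If moreover $G$ is not log canonical at a point $x'$, the multiplier ideal vanishes at $x'$, and the section can be chosen to vanish there too. In particular, Proposition \ref{prop:center} shows that $K_X+L$ is globally generated.

Let $x\neq x'$. By Proposition \ref{prop:center}, choose $G'$ of degree at most $\lambda'$ that is log canonical at $x'$ and has $\{x'\}$ as a center. If $G'$ is not log canonical at $x$, the preceding paragraph separates the two points. Otherwise take a $\Q$-divisor $H$ of very small degree that passes through $x'$ and misses $x$. For small $\varepsilon>0$, the divisor $B=(1-\varepsilon)G'+H$ is klt at $x$ and not log canonical at $x'$. Apply Proposition \ref{prop:center} to $B$ at $x$. The total degree is less than $2\lambda<1$, so the preceding paragraph applies again. Hence the morphism defined by $|K_X+L|$ is injective.

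\subsection{Tangent vectors}
Let $\Sigma\subseteq X$ be the closed set of points $x$ at which $H^0(X,K_X+L)\to\O_{X,x}/\m_x^2$ is not surjective. Suppose that $\Sigma$ has codimension at most $2$, and choose a subvariety $T\subseteq\Sigma$ of codimension exactly $2$. Let $F\subset\C$ be a countable algebraically closed field over which $X$, $L$ and $T$ are defined. Choose $x\in T$ outside all proper subvarieties of $T$ defined over $F$. By Proposition \ref{prop:good}, $x$ is a good point of $T$.

Let $Z$ be any complex subvariety with $x\in Z\not\subseteq T$. Choose a smooth point $y$ of $Z$ outside all subvarieties of $X$ that are defined over $F$ and do not contain $Z$. Let $W$ be the smallest subvariety defined over $F$ that contains $y$. Then $W$ contains $Z$, hence $x$, and hence $T$. Since $Z\not\subseteq T$, it contains $T$ strictly, and so it has codimension at most $1$. By Proposition \ref{prop:good}, $y$ is a good point of $X$.

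Thus Corollary \ref{cor:delta} applies. The divisor $\Delta$ that it provides satisfies the hypotheses of Proposition \ref{prop:trace}, which gives $x\notin\Sigma$. This contradiction shows that $\Sigma$ has codimension at least $3$. The morphism is proper and injective, and it is unramified on $X\setminus\Sigma$. It is therefore an embedding on $X\setminus\Sigma$. \qed

\appendix

\section{Random variables with constant sum}\label{sec:app}

Among nonnegative random variables of mean $1$, the exponential one has the largest differential entropy, namely $1$. We need $s$ variables that nearly attain this value and have a constant sum. We obtain them from a theorem of B.~Wang and R.~Wang.

\begin{thm}[{\cite[\S2]{WW11}}]\label{thm:WW}
Consider a probability distribution with a decreasing density on $[0,b]$ and with mean $\mu\geq b/s$. Then there are $s$ random variables, each with this distribution, whose sum is almost surely $s\mu$.
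\end{thm}

\begin{lemma}\label{lem:mix}
Let $n\geq3$ and $s=\lceil\log(11n)\rceil+1$. There are nonnegative random variables $U^{(1)},\dots,U^{(s)}$ with a common density such that $\sum_\nu U^{(\nu)}=s$ and, for every $\theta>0$,
\[H(\lfloor\theta U^{(\nu)}\rfloor)\geq\log\theta+1-\frac1{11n-1}.\]
\end{lemma}

\begin{proof}
Put $b=s-1$, so that $b\geq4$ and $e^b\geq11n$. The density $e^{-u}/(1-e^{-b})$ on $[0,b]$ has mean $\mu=1-b/(e^b-1)$. Since $b(b+1)\leq e^b-1$, we have $\mu\geq b/s$. Apply Theorem \ref{thm:WW} and divide the resulting variables by $\mu$. Their sum is then $s$, and each has differential entropy
\[\mu+\log(1-e^{-b})-\log\mu\;\geq\;1+\log(1-e^{-b})\;\geq\;1-\frac1{e^b-1}.\]
Multiplication by $\theta$ adds $\log\theta$ to the differential entropy. Finally, the Shannon entropy of the integer part of a random variable is at least its differential entropy, by Jensen's inequality on each unit interval.
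\end{proof}

\end{document}
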